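\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wind}{\mathrm{wind}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{The semi-classical spectrum does not determine a generic Hamiltonian flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a generic $h$-pseudo-differential operator on $\R^n$, $n\geq 2$, is not spectrally rigid. It belongs to a one-parameter family of operators with exactly the same spectrum for every $h$, whose classical flows are pairwise not conjugate by any homeomorphism preserving the energy. The family can also start from a generic Schr\"odinger operator. The deformation is arbitrarily small and can be supported arbitrarily close to the lowest critical level.\medskip\\
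Keywords : Semi-classical analysis; Trace formula; Inverse spectral problems; KAM tori.
\end{abstract}

\section{Introduction.}
Let $P_h$ be a self-adjoint $h$-admissible operator on $L^2(\R^n)$, in the sense of \cite{Rob}, with principal symbol $p$ and Hamiltonian flow $\Phi_t$. Near an energy $E$ where its spectrum consists of eigenvalues $\lambda_j(h)$, one forms the sums
\begin{equation}\label{gamma}
\gamma(E,\varphi,h)=\sum_{|\lambda_j(h)-E|\leq\varepsilon}\varphi\Big(\frac{\lambda_j(h)-E}{h}\Big).
\end{equation}
The trace formula describes them, for small $h$, by the fixed points of $\Phi_t$ on $\Sigma_E=p^{-1}(E)$. These are closed orbits on a regular level \cite{Gut,DG}, together with equilibria on a critical one \cite{BPU,Cam}. Much of the interest of this correspondence comes from reading it backwards, as in \cite{Cam2}. The general question is whether there is a map
\begin{equation*}
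\big(\mathrm{spec}\,P_h\big)_{h>0}\ \longmapsto\ \text{the system }(p,\Phi_t)\text{, up to canonical transformations.}
\end{equation*}

For $n=1$, V\~u Ng\d{o}c \cite{Vu} proved that such a map exists under generic assumptions. In higher dimension the spectrum determines Birkhoff normal forms at the bottom of a non-resonant well \cite{GPU}, and a generic analytic well in the plane among analytic potentials \cite{Wei}. The joint spectrum determines a toric system \cite{CPV}. There are also rigidity theorems: negatively curved surfaces have no non-trivial isospectral deformation \cite{GK}, and isospectral deformations of billiards preserve the normal forms along KAM tori \cite{PT}.

V\~u Ng\d{o}c remarks in \cite{Vu} that his theorem is not expected to persist for $n\geq2$. However, the counterexamples known to us in this kind of problem are exceptional. Exactly isospectral manifolds are built from group symmetries \cite{Sun,GW}, including those whose geodesic flows behave differently \cite{Sch}. The potentials of \cite{GH,West} are also specially designed, and only their asymptotic invariants agree. Such examples leave open the possibility that a typical system is determined by its exact spectrum, or at least cannot be deformed.

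We show that neither is true. For $n\geq2$ a generic operator has an exactly isospectral deformation along which the flow changes, already as a topological flow. No symmetry or integrability is assumed.

The mechanism is the following. Near a Diophantine torus the actions commute with $P_h$ up to errors that vanish to infinite order. One can therefore rotate a very thin layer of phase space by a large angle, through a unitary conjugation that hardly changes the operator. Generically this layer is crossed by a one-parameter family of closed orbits, which can be recognized by its period. The rotation makes the family wind around the torus within a very short range of energies. Infinitely many such conjugations converge, at the level of operators, to an isospectral limit. A homeomorphism conjugating the two flows would have to send arbitrarily short paths to paths of a fixed size, which is impossible.

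Taking limits of conjugates is the method of Anosov and Katok \cite{AK,Kat}, who start from periodic flows. The quantum normal form along a torus goes back to Colin de Verdi\`ere \cite{CdV}, see also Popov \cite{Pop}. The use of a generic large distortion to exclude conjugacies is in the spirit of \cite{BCW}. What we add is the winding obstruction, and the fact that it can be produced in a generic system at an arbitrarily small cost in the full symbol.

\section{Hypotheses and main result.}
We assume $n\geq 2$ and $0<h\leq 1$. We write $z=(x,\xi)$, and $a^w$ for the $h$-Weyl quantization of $a$. Recall that $Q_h$ is $h$-admissible if, for all $N$,
\begin{equation*}
Q_h=\sum_{j<N}h^jq_j^w+h^NR_N(h),
\end{equation*}
where the $q_j$ and all their derivatives are dominated by one tempered weight, and $R_N(h)$ is uniformly bounded on $L^2$. We fix a reference operator and a space of perturbations.\medskip\\
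$(H_1)$ \textit{$Q_h$ is $h$-admissible with real symbols, and self-adjoint on a domain containing $\mathcal{S}(\R^n)$. Its principal symbol $q_0$ tends to $+\infty$ at infinity.}\medskip\\
$(H_2)$ \textit{$\cX$ is one of the following Fr\'echet spaces of real functions.}

(A) \textit{$\cX=\mathcal{S}(T^*\R^n)$.}

(B) \textit{$\cX=\mathcal{S}(\R^n_x)$, and $Q_h=-h^2\Delta+V(x)$.}\medskip\\
For $u\in\cX$ we put $P_h=Q_h+u^w$ and $p=q_0+u$. A subset of $\cX$ is residual if it contains a countable intersection of dense open sets.\medskip\\
\textbf{Deformations.} Let $B\subset T^*\R^n$ be compact. We denote by $\cK_B$ the space of families $K(s,h)$ of bounded self-adjoint operators, norm-continuous in $s\in[0,1]$, such that for all $m$
\begin{equation*}
K(s,h)=\sum_{j<m}h^jk_j(s,\cdot)^w+h^mR_m(s,h).
\end{equation*}
Here the $k_j$ are real, smooth in $(s,z)$ and supported in $[0,1]\times B$, and $R_m$ is uniformly bounded. We set
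\begin{equation*}
\|K\|_m=\sum_{j<m}\|k_j\|_{C^{m+2n+1}}+\sup_{s,h}\|R_m(s,h)\|.
\end{equation*}
Since $\|k^w\|\leq C_B\|k\|_{C^{2n+1}}$, we have $\|K\|_m\leq C_B\|K\|_{m'}$ for $m\leq m'$, with $C_B\geq 1$. These norms make $\cK_B$ a Fr\'echet space. The operators $P_h+K(s,h)$ are self-adjoint and $h$-admissible, with principal symbols $p_s=p+k_0(s,\cdot)$.\medskip\\
\textbf{Equivalent systems.} Two proper Hamiltonians $p,p'$, with flows $\Phi_t,\Phi'_t$, are \textit{equivalent over} an open interval $J$ if there is a homeomorphism $\psi:p^{-1}(J)\to p'^{-1}(J)$ such that
\begin{equation*}
p'\circ\psi=p,\qquad \psi\circ\Phi_t=\Phi'_{\pm t}\circ\psi\quad\text{for all }t.
\end{equation*}
Any symplectic or anti-symplectic diffeomorphism with $p'\circ\psi=p$ is such a map.

\begin{theorem}\label{main}
Assume $(H_1)$ and $(H_2)$. There is a residual set $\mathcal{R}\subset\cX$ with the following property. For $u\in\mathcal{R}$ and $\varepsilon>0$ there exist a compact set $B\subset\{p<\min p+\varepsilon\}$, a non-empty open interval $J\subset\,]\min p,\min p+\varepsilon[$ and $K\in\cK_B$, with $K(0,h)=0$, such that :\\
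(1) For all $s$ and $h$, the operator $P_h+K(s,h)$ has the same spectrum as $P_h$, and its isolated eigenvalues have the same multiplicities.\\
(2) If $s\neq s'$, the symbols $p_s$ and $p_{s'}$ are not equivalent over any non-empty open subinterval of $J$.\\
Moreover $K$ can be chosen in any neighborhood of $0$ in $\cK_B$.
\end{theorem}

\begin{corollary}
For generic $u$, a continuum of pairwise inequivalent Hamiltonian systems have quantizations with exactly the same distributions (\ref{gamma}) as $P_h$, for all $E$, $\varphi$ and $h$.
\end{corollary}

\begin{remark}\rm
In case (B) the deformed operators are not Schr\"odinger operators, so there is no conflict with the determination of a potential among potentials. In both cases the lower order symbols change with $s$, and the deformation is smooth but not analytic.
\end{remark}

The minimum of $p$ serves only to produce invariant tori. A \textit{KAM torus} of $p$ is a smooth invariant Lagrangian torus $\Lambda$ on which the flow is smoothly conjugate to a linear flow with Diophantine frequency $\omega$. The Birkhoff normal form gives symplectic coordinates $(\theta,I)\in\T^n\times\R^n$ near $\Lambda=\{I=0\}$, with $\T=\R/2\pi\Z$, in which
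\begin{equation}\label{bnf}
p=F(I)+\cO(|I|^\infty),\qquad \nabla F(0)=\omega.
\end{equation}
The torus is \textit{non-degenerate} if it satisfies the iso-energetic condition
\begin{equation}\label{iso}
\det\begin{pmatrix}F''(0)&\omega\\ {}^t\omega&0\end{pmatrix}\neq0.
\end{equation}
$(H_3)$ \textit{For some $u_*\in\cX$, the symbol $q_0+u_*$ has a non-degenerate KAM torus $\Lambda_*$, of energy $E_*$.}\medskip\\
We fix a relatively compact tubular neighborhood $\Omega$ of $\Lambda_*$, as small as we like, with its projection $\Theta:\overline\Omega\to\Lambda_*\simeq\T^n$. Theorem \ref{main} will follow from a local statement, valid at any energy.

\begin{theorem}\label{local}
Under $(H_1)$ to $(H_3)$ there are an open neighborhood $\cN$ of $u_*$ and an open interval $J\ni E_*$ with the following property. For $u$ in a residual subset of $\cN$ there exist arbitrarily small $K\in\cK_{\overline\Omega}$, with $K(0,h)=0$, satisfying (1) and (2).
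\end{theorem}

\section{Unitary conjugations.}
From now on $\cK=\cK_{\overline\Omega}$. Fix a smooth $\zeta:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. A \textit{generator} is a family
\begin{equation*}
A=\zeta(h/h_1)A^0,\qquad A^0=\sum_{j\leq m}h^ja_j^w,
\end{equation*}
where $0<h_1\leq1$ and the $a_j\in C_0^\infty(\Omega)$ are real. We write $g_t$ for the Hamiltonian flow of $a_0$ and, for $t\in[0,1]$,
\begin{equation*}
U(t)=e^{-itA/h},\qquad D_A(t)=U(t)^*P_hU(t)-P_h.
\end{equation*}
The Moyal bracket $\{a,b\}_h$ is the formal symbol of $\frac ih[a^w,b^w]$. Its terms are bidifferential operators with real coefficients, and the first one is $H_ab$. We need Egorov's theorem (see \cite{Rob}) with some control of the constants, so we recall its proof.

\begin{lemma}\label{egorov}
Let $A$ be a generator.\\
(i) For a smooth $\kappa:[0,1]\to[0,1]$, the map $K\mapsto U(\kappa(s))^*K(s)U(\kappa(s))$ is continuous on $\cK$. It changes the principal symbol $k_0$ into $k_0\circ g_{\kappa(s)}$.\\
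(ii) $D_A$ belongs to $\cK$, has principal symbol $p\circ g_t-p$, and depends continuously on $u\in\cX$.
\end{lemma}
\textit{Proof.} Let $a=\sum h^ja_j$. We solve $\partial_tb=\{a,b\}_h$, with $b(0)=\sum h^jk_j$, order by order. The equation for $b_j$ is $\partial_tb_j=H_{a_0}b_j+r_j$, where $r_j$ is a bidifferential expression in the $a_i$ and the $b_l$ with $l<j$. Thus $b_j$ is obtained from $k_0,\dots,k_j$ by finitely many differentiations, multiplications by derivatives of the $a_i$, compositions with $g_t$ and integrations in $t$. In particular it is supported in $\overline\Omega$.

Put $Z_N(t)=\sum_{j<N}h^jb_j(t)^w$. The composition theorem and the Calder\'on--Vaillancourt theorem give
\begin{equation*}
\partial_tZ_N=\tfrac ih[A,Z_N]+\cO(h^N)
\end{equation*}
in operator norm. The constant is polynomial in finitely many derivatives of the $a_i$ and $b_j$. The cut-off only affects this constant, since $\zeta(h/h_1)-1=\cO(h^\infty)$. By Duhamel's formula, $U(t)^*Z_N(0)U(t)=Z_N(t)+\cO(h^N)$. Conjugation preserves the norm of the remainder of $K$, and (i) follows.

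The operator $A$ maps $L^2$ to $\mathcal{S}$, so $U(t)$ preserves the domain of $P_h$ and
\begin{equation}\label{duhamel}
D_A(t)=\int_0^tU(\tau)^*\,\tfrac ih[A,P_h]\,U(\tau)\,d\tau.
\end{equation}
By the composition theorem, $\frac ih[A,P_h]$ lies in $\cK$ and depends continuously on $u$. Hence (ii) follows from the proof of (i). \fin

\noindent\textbf{A convention.} Our constructions depend on a small parameter $\rho$ and a large integer $M$. In $\cO(\rho^{-*})$ and $\cO(\rho^{M-*})$, the star denotes an exponent \textit{independent of $M$ and $\rho$}. For functions, the bound is meant for each derivative, and the exponent may depend on the derivative. Only finitely many such exponents are used at a time. We always choose $M$ larger than these, and then $\rho$ small.

\begin{lemma}\label{cutoff}
Let $u$ and $a_0,\dots,a_m$ depend on $\rho$. Assume that $u$, the $a_j$ and $g_t$, for $|t|\leq1$, are $\cO(\rho^{-*})$. Assume also that the coefficients of $h^0,\dots,h^m$ in the symbol of $\frac ih[A^0,P_h]$ are $\cO(\rho^{M-*})$. Then, for a suitable $h_1$,
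\begin{equation*}
\|D_A\|_m=\cO(\rho^{M-*})+\cO(\rho).
\end{equation*}
\end{lemma}
\textit{Proof.} Apply (\ref{duhamel}) and the previous construction to $A^0$, without cut-off. We obtain
\begin{equation*}
D_{A^0}(t)=\sum_{j\leq m}h^jd_j(t)^w+h^{m+1}R(t,h),
\end{equation*}
where $\|d_j\|_{C^{m+2n+1}}\leq\eta=\cO(\rho^{M-*})$ and $\|R\|\leq\mu=\cO(\rho^{-*})$, with $\mu\geq1$.

Now $D_A(t)=D_{A^0}(t\zeta(h/h_1))$. We compare it with $\sum_{j<m}h^jd_j(t)^w$. For $h\leq h_1$ the difference has norm at most $h^m(C\eta+\mu h_1)$. For $h_1\leq h\leq 2h_1$ its norm is at most $C\eta+2\mu h_1h^m$. For $h\geq 2h_1$ we have $D_A=0$, and its norm is at most $C\eta$. Therefore
\begin{equation*}
\|D_A\|_m\leq C(\eta h_1^{-m}+\mu h_1),
\end{equation*}
and we take $h_1=\rho/\mu$. \fin

\section{Classical dynamic near a KAM torus.}
We use two known theorems. The first is the iso-energetic KAM theorem, in the smooth category \cite{Arn,Pos,Bos,BH}.

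\begin{theorem}\label{kam}
(a) Let $\Lambda_*$ be a non-degenerate KAM torus of $p_*$, of energy $E_*$. If $p$ is $C^\infty$-close to $p_*$ near $\Lambda_*$ and $E$ is close to $E_*$, then $p^{-1}(E)$ contains a non-degenerate KAM torus which is $C^1$-close to $\Lambda_*$.\\
(b) Consider a non-degenerate minimum with rationally independent frequencies $\omega$ and Birkhoff normal form $F$. If $\det F''(0)\neq0$ and (\ref{iso}) holds, every neighborhood of the minimum contains non-degenerate KAM tori.
\end{theorem}

A periodic orbit is \textit{non-degenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map inside the energy surface. The second theorem is due to Robinson \cite{Robi} in case (A) and to Bernard \cite{Ber} in case (B). It applies here because the energy surfaces are compact.

\begin{theorem}\label{bumpy}
Fix $E$. For $u$ in a dense subset of $\cX$, the value $E$ is regular for $p$, and all periodic orbits on $\Sigma_E$ are non-degenerate, as well as their iterates.
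\end{theorem}

We choose $\cN$ and $J$ by Theorem \ref{kam} (a). For all $u\in\cN$ and $E\in J$, the surface $\Sigma_E$ then contains a non-degenerate KAM torus $\Lambda\subset\Omega$ such that $\Theta:\Lambda\to\T^n$ is a homotopy equivalence.\medskip\\
\textbf{Cylinders and their winding.} A \textit{cylinder} of $p$ over $[E_0,E_1]$ is a continuous family of non-degenerate periodic orbits $\Gamma_E\subset\Sigma_E$, with minimal periods $T(E)$. We call $\Gamma_{E_0}$ and $T(E_0)$ its initial orbit and initial period. A \textit{section} is a continuous path $E\mapsto z(E)\in\Gamma_E$. The implicit function theorem gives two facts.\medskip\\
(C1) Let $(z(E),\tau(E))$ be continuous on $[E_0,E_1]$, with $z(E)\in\Sigma_E$ fixed by $\Phi_{\tau(E)}$. If $z(E_0)\in\Gamma_{E_0}$ and $\tau(E_0)=T(E_0)$, then $z$ is a section. Indeed, the set of energies where $z(E)\in\Gamma_E$ and $\tau(E)=T(E)$ is open and closed.\medskip\\
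(C2) A cylinder has a unique continuation to Hamiltonians $C^2$-close to $p$. The two cylinders have uniformly close parametrizations by $[E_0,E_1]\times\T$. So each section of one is uniformly close to a section of the other.\medskip

The \textit{winding} of a path $z$ in $\Omega$ is the distance between the endpoints of a lift of $\Theta\circ z$ to $\R^n$. For a cylinder $\cC\subset\Omega$, let $\wind(\cC)$ be the infimum of the windings of its sections. By (C2) it varies continuously with the Hamiltonian. Since $\Theta$ is uniformly continuous, there is $c_0>0$ such that
\begin{equation}\label{c0}
\text{a path in $\Omega$ of winding }>1\text{ has diameter }\geq c_0.
\end{equation}
The flow $g_t$ of a generator, for $|t|\leq1$, changes windings by at most a constant depending on the generator.

Let $\delta>0$, and let $\cC$ be a cylinder with initial period $T$. We say that $\cC$ is \textit{$\delta$-marked} if every point of $\Sigma_{E_0}$ fixed by $\Phi_T$ lies on the initial orbit of one of finitely many cylinders over $[E_0,E_1]$, each having initial period $T$ and a section of diameter $<\delta$.

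\begin{lemma}\label{stable}
If $\cC$ is $\delta$-marked, then $T$ is isolated in the set of periods of $p$ on $\Sigma_{E_0}$. The continuation of $\cC$ is $\delta$-marked for all Hamiltonians $C^2$-close to $p$.
\end{lemma}
\textit{Proof.} Let $\tilde p\to p$ and $\tilde T\to T$. Let $\tilde z$ be a $\tilde T$-periodic point of $\tilde p$, of energy $E_0$. Any accumulation point of $\tilde z$ is fixed by $\Phi_T$, so it lies on one of the cylinders of the definition. By the implicit function theorem, $\tilde z$ eventually lies on the continuation of that cylinder, and $\tilde T$ is its initial period. The first claim is the case $\tilde p=p$. For the second, take for $\tilde T$ the initial period of the continuation of $\cC$, and use (C2). \fin

\begin{lemma}\label{mark}
If a cylinder of $p$ has a section of diameter $<\delta$, its continuation is $\delta$-marked after an arbitrarily small change of $u$.
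\end{lemma}
\textit{Proof.} By Theorem \ref{bumpy} we may assume that $\Sigma_{E_0}$ is regular and that its periodic orbits and their iterates are non-degenerate. Let $\Gamma$ be the initial orbit and $T$ its period. Only finitely many orbits have period at most $T+1$, and a small perturbation creates no new one of period at most $T+\frac12$. We change the period of $\Gamma$ and leave the other orbits untouched.

In case (A), replace $p-E_0$ by $e^v(p-E_0)$. Here $v\geq0$ is small, non-zero at a point of $\Gamma$, and supported away from the other orbits. Then $\Gamma$ is still an orbit, with a slightly smaller period. This new period belongs to no other orbit.

In case (B), write $p=|\xi|^2+W(x)$. Two projected trajectories that meet in $\{W<E_0\}$ have velocities of the same length. So they either have different tangents or coincide up to the reversal $\xi\mapsto-\xi$. Hence, near some point, the projections of our finitely many orbits reduce to one arc, which belongs only to $\Gamma$ and its reverse. Replace $E_0-W$ by $e^v(E_0-W)$. Here $v\geq0$ is small, non-zero at this point and supported near it, and $\nabla v$ is tangent to the arc along the arc. The arc remains a geodesic of the Jacobi metric $(E_0-W)dx^2$, and it is traversed faster. The new period belongs only to $\Gamma$ and its reverse. The reverse is the initial orbit of the mirror cylinder, which also has a section of diameter $<\delta$. \fin

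\noindent\textbf{Creation of a long cylinder.} Fix $u\in\cN$, an energy $E_0\in J$ and a torus $\Lambda\subset\Sigma_{E_0}$ as above, with coordinates (\ref{bnf}). We may assume $\omega_n>0$. Write $\theta=(\phi,\theta_n)$, $I=(y,I_n)$ and $\omega=(\omega',\omega_n)$. Solve $F(I)=E$ as $I_n=-f(y,E)$. Then $\partial_yf=\partial_yF/\partial_{I_n}F$, and (\ref{iso}) says that $\partial_y^2f(0,E_0)$ is invertible.

Let $\ell$ be a large prime and $\rho=1/\ell$. Choose $\nu=(\nu',\ell)\in\Z^n$ with $\rho\nu'=\omega'/\omega_n+\cO(\rho)$. Since $\omega'/\omega_n\notin\Z^{n-1}$, the vector $\nu$ is primitive for large $\ell$. For $|E-E_0|\leq\rho$, define $y(E)$ and $I(E)$ by
\begin{equation*}
\partial_yf(y(E),E)=\rho\nu',\qquad I(E)=\big(y(E),-f(y(E),E)\big)=\cO(\rho).
\end{equation*}
On the torus $\Lambda_\rho=\{I=I(E_0)\}$ the orbits of $F$ are closed and parallel to $\nu$. The angles $k_l\cdot\theta$, where $k_l=\ell e_l-\nu_le_n$ and $l<n$, are constant along them.

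For a function $w$, let $\bar w(\phi,y,E)$ be its time integral along the trajectory of $F$ that starts at $(\phi,0,y,-f(y,E))$ and stops when $\theta_n=2\pi\ell$.

\begin{lemma}\label{melnikov}
For small $\rho$ there exist $\phi_0$ and $w\in\cX$, supported in a fixed compact set of its variables, with $w=\cO(\rho^{-*})$, such that
\begin{equation*}
\partial_\phi\bar w=0,\qquad \partial^2_\phi\bar w\geq c\rho^2\,\mathrm{Id}\qquad\text{at }(\phi_0,y(E_0),E_0).
\end{equation*}
\end{lemma}
\textit{Proof.} In case (A), take $\phi_0=0$ and $w=\sum_{l<n}(1-\cos k_l\cdot\theta)$, multiplied by a fixed cut-off equal to $1$ near $\Lambda$.

In case (B), $w$ must depend on $x$ only. We first find a closed orbit whose projection has a well isolated arc. Since $p$ is strictly convex in $\xi$, the times at which the tangent space of $\Lambda$ along an orbit meets the vertical are isolated \cite{Dui}. So the projection of $\Lambda$ to $\R^n_x$ has interior points. By Sard's theorem it contains a regular value $x_0$. Over a small ball centered at $x_0$, both $\Lambda$ and $\Lambda_\rho$ consist of finitely many graphs. Let $\sigma_i(x)$ and $\sigma_i^\rho(x)$ be their angle coordinates, lifted to $\R^n$. Then $\sigma_i^\rho\to\sigma_i$ smoothly as $\rho\to0$.

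We claim that for $i\neq1$ the range of $d\sigma_i-d\sigma_1$ at $x_0$ is not contained in $\R\omega$. The velocities $v_i$ of the sheets of $\Lambda$ at $x_0$ are distinct, have the same length, and satisfy $d\sigma_i(v_i)=\omega$. If $v_i$ is not parallel to $v_1$, then $(d\sigma_i-d\sigma_1)v_1\notin\R\omega$. Otherwise $v_i=-v_1$. As orbits are dense in $\Lambda$, the reversal then preserves $\Lambda$. It reverses the linear flow, so it acts by $\theta\mapsto\theta_0-\theta$. Hence $d\sigma_i-d\sigma_1=-2d\sigma_1$, which is invertible. This proves the claim.

The vectors $\rho k_l$ tend to a basis of $\omega^\perp$. So for each $i\neq1$ there is an $l$ such that
\begin{equation*}
\tau_i=\rho\,k_l\cdot(\sigma_i^\rho-\sigma_1^\rho)
\end{equation*}
has a directional derivative bounded away from $0$ on a fixed smaller ball. Suppose that the orbit of $F$ through $\sigma_1^\rho(x)$ passes on the sheet $i$ above a point within $\rho^2$ of $x$. Then $\tau_i(x)\in2\pi\rho\Z+\cO(\rho^2)$. The points $x$ with this property form a set of measure $\cO(\rho)$. We can therefore choose $x_1$ in the smaller ball for which it happens for no $i\neq 1$. Let $\Gamma$ be the closed orbit through $\sigma_1^\rho(x_1)$.

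The lifts of $\Gamma$ to $\R^n$ are parallel lines, at mutual distances at least $2\pi/|\nu|\geq c\rho$. Hence the projection of $\Gamma$ meets the ball $|x-x_1|\leq\rho^2$ along a single arc $\alpha$, of bounded geometry. Put
\begin{equation*}
w(x)=\chi_1\big((x-x_1)/\rho^2\big)\,\mathrm{dist}(x,\alpha)^2,
\end{equation*}
where $\chi_1\geq0$ is smooth, supported in the open unit ball, and $\chi_1(0)>0$. Let $(\phi_0,0)$ be a point of $\Gamma$. Then $\bar w\geq0$, and $\bar w$ vanishes at $(\phi_0,y(E_0),E_0)$. For $\phi$ close to $\phi_0$, the translated orbit projects near $x_1$ at a distance at least $c|\phi-\phi_0|$ from $\alpha$. It spends a time at least $c\rho^2$ where $\chi_1\geq\chi_1(0)/2$. Thus $\bar w\geq c\rho^2|\phi-\phi_0|^2$ there. \fin

The next lemma is Poincar\'e's continuation of resonant orbits. What matters is that the exponent $b$ does not depend on $M$.

\begin{lemma}\label{cylinder}
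There is $b\geq1$ with the following property. For $M$ large and $\rho$ small, $p+\rho^Mw$ has a cylinder $\cC\subset\Omega$ over $[E_0,E_1]$, where $E_1=E_0+\rho^b$, such that :\\
(i) $\cC$ has a section of diameter $\cO(\rho)$.\\
(ii) $I=I(E)+\cO(\rho^{M-*})$ on the orbit $\Gamma_E$.\\
(iii) The angles along the orbits $\Gamma_E$ lift to $\R^n$, continuously in $E$, within a distance $\cO(\rho)$ of the line $(\phi_0,0)+\R\nu$.
\end{lemma}
\textit{Proof.} In the region $|I|=\cO(\rho)$ the remainder in (\ref{bnf}) is $\cO(\rho^\infty)$. There the surface of energy $E$ of $p+\rho^Mw$ is a graph
\begin{equation*}
-I_n=f(y,E)+\rho^M\frac{w}{\partial_{I_n}F}+\cO(\rho^{2M-*}).
\end{equation*}
With $\theta_n$ as time, $(\phi,y)$ follows Hamilton's equations for the right hand side. Let $(\phi_1,y_1)$ be the image of $(\phi,y)$ after the time $2\pi\ell$. The unperturbed flow is the shear $(\phi,y)\mapsto(\phi+\theta_n\partial_yf,y)$, whose derivatives are $\cO(\rho^{-1})$ on this time interval. Variation of constants therefore gives
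\begin{equation}\label{return}
\big(\phi_1-\phi-2\pi\nu',\ \rho^{-M}(y-y_1)\big)=\big(2\pi\ell(\partial_yf-\rho\nu'),\ \partial_\phi\bar w\big)+\cO(\rho^{M-*}).
\end{equation}
The main term vanishes at $(\phi_0,y(E_0),E_0)$. Its Jacobian in $(\phi,y)$ at this point is
\begin{equation*}
\begin{pmatrix}0&2\pi\ell\,\partial_y^2f\\ \partial_\phi^2\bar w&\partial_y\partial_\phi\bar w\end{pmatrix}.
\end{equation*}
By Lemma \ref{melnikov} there is $c\geq1$, independent of $M$, such that the inverse of this matrix and the $C^2$ norm of the main term are at most $\rho^{-c}$.

Put $b=4c+2$ and take $M$ large. For $E\in[E_0,E_1]$ the contraction principle applies in the ball of radius $\rho^{2c+1}$ centered at $(\phi_0,y(E_0))$. It gives a zero of the left hand side of (\ref{return}), continuous in $E$, at which the Jacobian is invertible. This zero is a non-degenerate fixed point of the return map. The orbit has the primitive homotopy class $\nu$, so its period is minimal. The zeros form the section in (i). The first component of (\ref{return}) gives $y=y(E)+\cO(\rho^{M-*})$. The equations of motion then give (ii) and (iii). \fin

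\section{Normal forms and approximate symmetries.}
We keep $u$ and $\Lambda$ as above. Let $\mathbf{p}=\sum h^jp_j$ be the formal symbol of $P_h$. A function is \textit{flat} if it vanishes to infinite order on $\Lambda$. The next lemma is a formal version of the quantum normal form of \cite{CdV,Pop}.

\begin{lemma}\label{qbnf}
For each $m$ there are real differential operators $S_0=1,S_1,\dots,S_m$ near $\Lambda$ with the following property. For every real function $\chi(I)$, the coefficients of $h^0,\dots,h^m$ in
\begin{equation*}
\Big\{\sum_{j\leq m}h^jS_j\chi,\ \mathbf{p}\Big\}_h
\end{equation*}
are finite sums of derivatives of $\chi$ multiplied by flat functions independent of $\chi$.
\end{lemma}
\textit{Proof.} Near $\Lambda$ we have the Weyl product $\star$ of $T^*\R^n$ and the Weyl product $\star'$ of the coordinates $(\theta,I)$. They come from two flat symplectic connections, so they have the same characteristic class and are equivalent \cite{Fed,GR}. This means that there is a formal series of differential operators $Y=1+hY_1+\cdots$ with $Y(a\star b)=Ya\star'Yb$.

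Suppose that the coefficients of $Y\mathbf p$ of order less than $j$ are functions of $I$ modulo flat functions. This is true for $j=1$, by (\ref{bnf}). Let $r$ be the coefficient of $h^j$, and $\bar r(I)$ its mean in $\theta$. Since $\omega$ is Diophantine, the equation
\begin{equation*}
\nabla F(I)\cdot\partial_\theta\beta=r-\bar r
\end{equation*}
can be solved in Taylor series in $I$. By Borel's lemma it has a smooth solution modulo flat functions. We compose $Y$ with the automorphism $\exp(ih^{j-1}\mathrm{ad}_{\star'}\beta)$, which is $1+h^jH_\beta+\cO(h^{j+1})$. This replaces $r$ by $\bar r$ modulo a flat function, and leaves the lower orders unchanged.

After $m$ steps, $Y\mathbf p$ is a function of $I$ up to flat terms and $\cO(h^{m+1})$. Functions of $I$ commute for $\star'$. Hence
\begin{equation*}
\{Y^{-1}\chi,\mathbf p\}_h=Y^{-1}\{\chi,Y\mathbf p\}'_h
\end{equation*}
has the stated form up to order $m$. Since $\mathbf p$ and the bracket are real, we may replace $Y^{-1}\chi$ by its real part. We then truncate it at order $m$. \fin

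\noindent\textbf{Twists.} Let $J'\subset J$ be a non-empty open interval and $m\geq1$. A \textit{twist of order $m$ in $J'$}, for $u\in\cN$, consists of a generator $A$ and a cylinder $\cC\subset\Omega$ of $p$ over an interval $[E_0,E_1]\subset J'$, such that
\begin{equation}\label{twist}
\|D_A\|_m<\frac1m,\qquad \cC\text{ is $\frac1m$-marked},\qquad \wind\big(g_1^{-1}(\cC)\big)>m.
\end{equation}
Here $g_1^{-1}(\cC)$ is a cylinder of $p\circ g_1$.

\begin{proposition}\label{dense}
The set of $u$ which have a twist of order $m$ in $J'$ is open and dense in $\cN$.
\end{proposition}
\textit{Proof.} With $A$ fixed, the three conditions are open, by Lemma \ref{egorov}, Lemma \ref{stable} and (C2).

For density, fix $u\in\cN$ and $E_0\in J'$, and use the notation of section 4. Any given seminorm of $\rho^Mw$ in $\cX$ is $\cO(\rho^{M-*})$. So $u+\rho^Mw$ is as close to $u$ as we wish. Let $\cC$ be its cylinder from Lemma \ref{cylinder}.

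Since $n\geq2$, we can choose $\vartheta\in\R^n$ orthogonal to $\nu$. Its length $r$ is a large constant, independent of $\rho$ and $M$. Let $\chi_0\in C_0^\infty(\R^n)$ be equal to $1$ near $0$, and put
\begin{equation*}
\chi(I)=\vartheta\cdot(I-I(E_1))\ \chi_0\big(\rho^{-b-1}(I-I(E_1))\big).
\end{equation*}
We take $a_j=S_j\chi$ for $j\leq m$, where the $S_j$ are those of Lemma \ref{qbnf} for the unperturbed $u$. Then
\begin{equation*}
g_t(\theta,I)=(\theta+t\nabla\chi(I),I).
\end{equation*}
The $a_j$ and $g_t$ are $\cO(\rho^{-*})$, and the $a_j$ are supported where $|I|=\cO(\rho)$. Flat functions are $\cO(\rho^\infty)$ in this region. So the first $m+1$ coefficients of $\frac ih[A^0,P_h]$ are $\cO(\rho^\infty)$. Adding $\rho^Mw^w$ to $P_h$ changes them by $\cO(\rho^{M-*})$. By Lemma \ref{cutoff}, the first condition in (\ref{twist}) holds for $u+\rho^Mw$, once $M$ is large and $\rho$ small.

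We now compute the winding. As $F(I(E))=E$, we have $|I(E_1)-I(E_0)|\geq c\rho^b$. By Lemma \ref{cylinder} (ii), for large $M$ we have $\nabla\chi=0$ on $\Gamma_{E_0}$ and $\nabla\chi=\vartheta$ on $\Gamma_{E_1}$. A section of $g_1^{-1}(\cC)$ is $g_1^{-1}\circ z$, where $z$ is a section of $\cC$. By Lemma \ref{cylinder} (iii), the lift of $\theta$ along $z$ increases by $\lambda\nu+\cO(\rho)$ for some real $\lambda$. Along $g_1^{-1}\circ z$ it increases by
\begin{equation*}
\lambda\nu-\vartheta+\cO(\rho).
\end{equation*}
Since $\vartheta\perp\nu$, this vector has length at least $r-1$, whatever $\lambda$ is. Near $\Lambda$, a lift of $\Theta$ has the form $L\theta+\cO(1)$ with a fixed $L\in GL_n(\Z)$. So the third condition in (\ref{twist}) holds if $r$ was chosen large enough.

Finally, $\cC$ has a section of diameter $<1/m$ when $\rho$ is small. By Lemma \ref{mark}, a further arbitrarily small change of $u$ makes it $\frac1m$-marked. This change preserves the other two conditions. \fin

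\section{Proof of the main result.}
We first prove Theorem \ref{local}. By Proposition \ref{dense}, every $u$ in a residual subset of $\cN$ has twists of all orders in all rational intervals $J'\subset J$. We fix such a $u$.\medskip\\
\textbf{Construction of the family.} Consider the triples made of a rational open interval contained in $J$ and two rationals $0<\alpha<\beta\leq1$. Let $(J_j,\alpha_j,\beta_j)$, $j\geq1$, list each triple infinitely often. Choose smooth functions $\kappa_j:[0,1]\to[0,1]$, equal to $0$ on $[0,\alpha_j]$ and to $1$ on $[\beta_j,1]$.

We select by induction a twist $(A_j,\cC_j)$ of order $m_j$ in $J_j$. Let $g^j_t$ be its flow, and let $E^j_0$ and $T_j$ be the initial energy and period of $\cC_j$. Starting from $W_0=1$ and $G_0=\mathrm{Id}$, we put
\begin{gather*}
W_j(s)=e^{-i\kappa_j(s)A_j/h}\,W_{j-1}(s),\qquad G_j(s)=g^j_{\kappa_j(s)}\circ G_{j-1}(s),\\
P^j(s)=W_j(s)^*P_hW_j(s).
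\end{gather*}
The principal symbol of $P^j(s)$ is $p^j_s=p\circ G_j(s)$, and $\cC_j^s=G_j(s)^{-1}(\cC_j)\subset\Omega$ is a cylinder of $p_s^j$. We also have
\begin{equation*}
P^j(s)-P^{j-1}(s)=W_{j-1}(s)^*\,D_{A_j}(\kappa_j(s))\,W_{j-1}(s).
\end{equation*}
Suppose that the first $j-1$ twists and a number $\varepsilon_j>0$ are chosen. By Lemma \ref{egorov}, the right hand side is the image of $D_{A_j}$ under a fixed continuous linear map of $\cK$. Uniformly in $s$, the map $G_{j-1}(s)^{-1}$ has a bounded Lipschitz constant and changes windings by a bounded amount. So, by (\ref{twist}), for $m_j$ large enough :\medskip\\
(a) $\|P^j-P^{j-1}\|_j\leq\varepsilon_j$.\\
(b) For $s\leq\alpha_j$, the cylinder $\cC_j^s$ is $\frac1j$-marked.\\
(c) For $s\geq\beta_j$, we have $\wind(\cC_j^s)>1$.\medskip

We next use Lemma \ref{stable}, (C2) and the compactness of $[0,1]$. They give $\eta_j>0$ such that, for every $s$ and every $\tilde p$ with $\|\tilde p-p_s^j\|_{C^2}\leq\eta_j$, the cylinder $\cC_j^s$ has a continuation in $\Omega$ which still satisfies (b) and (c). We take $\eta_j$ so small that the initial period of this continuation stays in an interval where $T_j$ is the only period of $p$ on $\Sigma_{E_0^j}$.

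We impose $\varepsilon_l\leq2^{-l}\min(1,\eta_1,\dots,\eta_{l-1})$. Then $P^j-P_h$ converges in $\cK$ to a limit $K$. We have $K(0,h)=0$, because $\kappa_j(0)=0$ for all $j$. Since each increment can be made small in any prescribed norm, $K$ can be taken arbitrarily small.\medskip\\
\textbf{The spectrum.} Fix $s$ and $h$. Each $P^j(s)$ is unitarily equivalent to $P_h$, and its difference with $P_h+K(s,h)$ tends to $0$ in operator norm. Hence the spectra are equal. The spectral projectors of each isolated eigenvalue converge in norm, so their ranks are equal. This proves (1).\medskip\\
\textbf{The flows.} For $l\geq j$, the symbols $p_s^l$ and their limit $p_s$ are within $\eta_j$ of $p_s^j$ in $C^2$. So $\cC_j^s$ continues to a cylinder $\tilde\cC_j^s$ of $p_s$, satisfying (b) and (c).

Its initial period is exactly $T_j$. Indeed, $p_s^l=p\circ G_l(s)$ has the same periods as $p$ on each energy surface. By the choice of $\eta_j$, the continuation of $\cC_j^s$ to $p_s^l$ has initial period $T_j$. We then let $l\to\infty$.

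Now let $s<s'$, and suppose that $\psi$ is an equivalence from $p_s$ to $p_{s'}$ over a non-empty open interval $J'\subset J$. Choose a triple $(J'',\alpha,\beta)$ with $\overline{J''}\subset J'$ and $s\leq\alpha<\beta\leq s'$. Let $j$ be one of the infinitely many indices at which this triple occurs.

Let $\Gamma'$ be the initial orbit of $\tilde\cC_j^{s'}$. Then $\psi^{-1}(\Gamma')$ is an orbit of $p_s$, of energy $E_0^j$ and period $T_j$. By (b), it is the initial orbit of a cylinder of $p_s$, with initial period $T_j$, which has a section $z_j$ with
\begin{equation*}
\mathrm{diam}(z_j)<1/j.
\end{equation*}
The map $\psi$ preserves energies and periods. By (C1), the path $\psi\circ z_j$ is therefore a section of $\tilde\cC_j^{s'}$. By (c) and (\ref{c0}),
\begin{equation*}
\mathrm{diam}(\psi\circ z_j)\geq c_0.
\end{equation*}
All the paths $z_j$ lie in the compact set $p_s^{-1}(\overline{J''})$, on which $\psi$ is uniformly continuous. Letting $j\to\infty$ gives a contradiction. This proves (2), and Theorem \ref{local}. \fin

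\noindent\textbf{Tori near the lowest critical level.} It remains to deduce Theorem \ref{main}. For a dense set of $u_*\in\cX$, the symbol $p_*=q_0+u_*$ attains its minimum at a non-degenerate critical point with rationally independent frequencies. Adding a quartic term at this point changes $F''(0)$ by an arbitrary symmetric matrix. In case (B), the terms $x_i^2x_j^2$ in the principal axes are enough for this. So we may also assume the two determinant conditions of Theorem \ref{kam} (b).

Fix $\varepsilon>0$. For each such $u_*$, there is a non-degenerate KAM torus in the open set
\begin{equation*}
\{\min p_*<p_*<\min p_*+\varepsilon\}.
\end{equation*}
Choose $\Omega$ with closure in this set. Shrink the neighborhood $\cN$ of Theorem \ref{local} so that $\min p<p<\min p+\varepsilon$ on $\overline\Omega$ for all $u\in\cN$. Every energy in $J$ is attained in $\Omega$, so $J\subset\,]\min p,\min p+\varepsilon[$.

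The union of these neighborhoods $\cN$ is open and dense. As $\cX$ is separable, it is the union of countably many of them. In each one, the conclusion of Theorem \ref{main} for this $\varepsilon$ holds outside a meager set. It therefore holds on a residual subset of $\cX$. We take for $\mathcal{R}$ the intersection of these subsets over $\varepsilon=1/k$, $k\geq1$. \fin

\end{document}
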